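\documentclass[a4paper,11pt,reqno]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[mathscr]{euscript}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{observation}[theorem]{Observation}
\numberwithin{equation}{section}

\newcommand\R{\mathbb R}
\newcommand\CC{\mathscr C}
\newcommand\KK{\mathscr K}
\newcommand\FF{\mathfrak F}
\newcommand\GG{\mathfrak G}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\link}{link}
\DeclareMathOperator{\spn}{span}

\begin{document}

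\title[Zero-avoiding complexes and Reay's dimension conjecture]{Deleted joins of zero-avoiding complexes and Reay's dimension conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Reay conjectured that any $(r-1)(d+1)+k+1$ points in general position in $\R^d$, where $0\le k\le d$, can be partitioned into $r$ parts whose convex hulls meet in a set of dimension at least $k$. We prove this for all $r$, $d$, and $k$. In particular, any $r(d+1)$ points in general position are the vertices of $r$ simplices with a common interior point, and Kalai's cascade conjecture holds for all sets in general position.

The proof uses a colorful Carath\'eodory theorem whose constraint is not a matroid, following the approach of Blagojevi\'c, Karasev, and Zsigri. Our constraint is a deleted join of zero-avoiding complexes. We show that this complex is highly connected when its ground set is not too large, and we treat larger ground sets by an exchange argument.
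\end{abstract}

\maketitle

\section{Introduction and statement of central results}\label{sec:intro}

By Tverberg's theorem \cite{Tverberg1966}, every set of at least $(r-1)(d+1)+1$ points in $\R^d$ has a partition into $r$ parts whose convex hulls share a point. A count of parameters suggests that each further point should raise the dimension of the intersection by one. Whether ordinary general position suffices for this is an old question of Reay. Section \ref{sec:intro:old} recalls what is known about it, and Section \ref{sec:intro:new} states our results.

\subsection{Reay's dimension conjecture so far}\label{sec:intro:old}

A set of points in $\R^d$ is in \emph{general position} if any $d+1$ or fewer of them are affinely independent. The following conjecture goes back to Reay \cite{Reay1968,Reay1979}; see also the survey of B\'ar\'any and Kalai \cite[Sec.\,5.2]{BaranyKalai2022}.

\begin{conjecture}\label{conj:reay}
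Let $r,d\ge1$ and $0\le k\le d$. Every set $X$ of $(r-1)(d+1)+k+1$ points in general position in $\R^d$ has a partition $X=X_1\sqcup\cdots\sqcup X_r$ such that
\[
\dim\big(\conv(X_1)\cap\cdots\cap\conv(X_r)\big)\ge k .
\]
\end{conjecture}

This is different from Reay's \emph{relaxed} Tverberg conjecture on pairwise intersecting parts, which we do not consider.

The case $k=0$ is Tverberg's theorem. Reay \cite{Reay1968} proved the conclusion under a much stronger genericity assumption, which holds for instance when the coordinates are algebraically independent. One cannot pass to the limit from there, because the intersection may collapse. The difficulty is that, for a set in general position, many flats spanned by disjoint subsets can still pass through one point.

The strongest earlier results known to us are due to Roudneff. In a series of papers \cite{Roudneff1990,Roudneff2001a,Roudneff2001b,Roudneff2009} he extended the range in which Conjecture \ref{conj:reay} is known to $d\le 8$, to $r\le 8$, and to $k=1$ with $d\le 24$.

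\subsection{New results}\label{sec:intro:new}

Our main result removes all restrictions on the parameters.

\begin{theorem}\label{thm:reay}
Conjecture \ref{conj:reay} is true for all $r$, $d$, and $k$.
\end{theorem}

The idea behind the proof comes from the constrained colorful Carath\'eodory theorems of Blagojevi\'c \cite{Blagojevic2025} and of Blagojevi\'c, Karasev, and Zsigri \cite{BKZ2026}, which build on work of Kalai and Meshulam \cite{KalaiMeshulam2005} and Holmsen \cite{Holmsen2016}. They show that the transversal in B\'ar\'any's theorem \cite{Barany1982} can be found inside a prescribed simplicial complex, as long as this complex has suitable homological connectivity. It does not have to be a matroid.

To describe the complex that we prescribe, let $Y$ be a finite set and let $B$ be a function from $Y$ to a real vector space of dimension $c$. As in \cite{BKZ2026}, the \emph{zero-avoiding complex} of $B$ is
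\[
\CC_B:=\{\sigma\subseteq Y: 0\notin\conv(B(\sigma))\}.
\]
We say that $B$ is in \emph{linear general position} if any $c$ or fewer members of the family $(B(y))_{y\in Y}$ are linearly independent. The \emph{deleted join} $\CC_1*_\Delta\cdots*_\Delta\CC_q$ of simplicial complexes on the ground set $Y$ consists of all tuples $(\sigma_1,\ldots,\sigma_q)$ of pairwise disjoint faces $\sigma_j\in\CC_j$. Such a tuple is identified with the subset $\bigcup_j\sigma_j\times\{j\}$ of $Y\times[q]$, where $[q]:=\{1,\ldots,q\}$.

The next two theorems involve explicit functions $g_c$ on the positive integers, one for each $c\ge1$. For $c\ge5$ we put $h:=c+1$, $\beta:=h(h+1)/4$, and
\begin{equation}\label{eq:g}
g_c(\delta):=\begin{cases}\delta,&\text{if }\delta\le h,\\ h+\beta\big(e^{(\delta-h)/\beta}-1\big),&\text{if }\delta\ge h.\end{cases}
\end{equation}
For $c\le4$ the function $g_c$ is defined in Appendix \ref{sec:app:small}.

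\begin{theorem}\label{thm:connectivity}
Let $c,\delta\ge1$ be integers, let $Y$ be a set of $N$ elements, and for $j\in[q]$ let $B_j\colon Y\to\R^{c_j}$ be in linear general position, where $1\le c_j\le c$. Suppose that
\[
c_1+\cdots+c_q\ge N+\delta-1\qquad\text{and}\qquad N\le g_c(\delta).
\]
Then $\CC_{B_1}*_\Delta\cdots*_\Delta\CC_{B_q}$ is homologically $(N-2)$-connected.
\end{theorem}

This deleted join contains a multiple chessboard complex in the sense of \cite{JVZ2017}. For $c=1$ it contains the $N\times q$ chessboard complex, which is $(N-2)$-connected for $q\ge2N-1$ by \cite{BLVZ1994}. That condition corresponds to $N\le\delta$. For our application it is essential that $N$ may be much larger than $\delta$.

Theorem \ref{thm:connectivity} yields the following statement about cones. It is of the same kind as Roudneff's conic Tverberg theorem \cite{Roudneff2001a}. Its point is that the vector $z$ lies outside $W$.

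\begin{theorem}\label{thm:cones}
Let $F_1,\ldots,F_q\subsetneq\R^D$ be linear subspaces of codimensions $c_1,\ldots,c_q$, where $q\ge1$. Let $c:=\max_jc_j$, and let $\delta$ be the codimension of $W:=F_1\cap\cdots\cap F_q$. Let $Y\subseteq\R^D$ be a set of $N:=c_1+\cdots+c_q-\delta+1$ vectors such that each projection $B_j\colon Y\to\R^D/F_j$ is in linear general position. Suppose that
\begin{enumerate}[label=\normalfont{(\arabic*)}]
\item $N\le g_c(\delta)$, or
\item $0\notin\conv(B_j(Y))$ for some $j$.
\end{enumerate}
Then there exist a vector $z\notin W$ and pairwise disjoint sets $Y_1,\ldots,Y_q\subseteq Y$ such that $z\in F_j+\cone(Y_j)$ for all $j\in[q]$.
\end{theorem}

Section \ref{sec:consequences} gives two corollaries and two examples. Section \ref{sec:method} explains the method and proves the colorful Carath\'eodory theorem that we need. Theorem \ref{thm:connectivity} is proved in Section \ref{sec:avoiding}. Section \ref{sec:circuits} contains the counting argument for $N>g_c(\delta)$, and Theorems \ref{thm:cones} and \ref{thm:reay} are proved in Section \ref{sec:proofs}. The numerical estimates, all of which can be checked by hand, are collected in Appendix \ref{sec:app}.

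\section{Applications of, and limits to, the central results}\label{sec:consequences}

We first spell out the case $k=d$ of Theorem \ref{thm:reay}.

\begin{corollary}
Every set of $r(d+1)$ points in general position in $\R^d$ can be partitioned into the vertex sets of $r$ simplices of dimension $d$ with a common interior point.
\end{corollary}

Let $T_r(X)$ be the set of points that lie in the convex hulls of $r$ pairwise disjoint subsets of $X$, and put $\dim\emptyset:=-1$. Kalai's cascade conjecture \cite{BaranyKalai2022} asserts that $\sum_{r=1}^{|X|}\dim T_r(X)\ge0$ for every finite $X\subseteq\R^d$. It is known for $d\le2$, for sufficiently generic sets, and when $\dim T_2(X)\le0$; see Sober\'on \cite{Soberon2026} and the references there.

\begin{corollary}
The cascade conjecture holds for every finite set in general position.
\end{corollary}

\begin{proof}
Write $|X|=(r-1)(d+1)+k+1$ with $0\le k\le d$. Theorem \ref{thm:reay}, applied to subsets of $X$, gives $\dim T_j(X)=d$ for $j<r$ and $\dim T_r(X)\ge k$. So the sum is at least $(r-1)d+k-(|X|-r)=0$.
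\end{proof}

Some upper bound on $N$ is needed in both auxiliary theorems.

\begin{observation}
Let $|Y|=c+1$, and let $B_1=B_2$ map $Y$ to the vertices of a simplex in $\R^c$ with $0$ in its interior. The deleted join is the boundary of a $(c+1)$-dimensional cross-polytope without two opposite facets. It is homotopy equivalent to $S^{c-1}$. So for $\delta=c$ the conclusion of Theorem \ref{thm:connectivity} fails at $N=g_c(c)+1$.
\end{observation}

\begin{observation}\label{obs:trivial}
Let $F_1=F_2$ be a hyperplane, and let $Y$ consist of two vectors on opposite sides of it. Then $c=\delta=1$ and $N=2$, and the conclusion of Theorem \ref{thm:cones} fails. A positive combination of the two vectors does lie in $F_1$, but this only produces a vector $z\in W$. Solutions of this kind are what our constraint has to exclude.
\end{observation}

\section{Outline of the method}\label{sec:method}

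Homology is reduced and has coefficients in a fixed field. A complex is \emph{homologically $n$-connected} if its homology vanishes in all degrees at most $n$. Every simplicial complex contains the empty face, unless it is called void. The complex $\{\emptyset\}$ has homology in degree $-1$ only. We write $\KK[U]$ for the subcomplex induced on $U$, and we put $\cone(\emptyset):=\{0\}$.

\subsection{Enlarging a family of simplices}

We pass from points in $\R^d$ to vectors in $\R^{d+1}$ and consider $r$ disjoint linearly independent sets whose cones have a common relative interior point. Let $F_1,\ldots,F_r$ be their spans and let $W$ be the intersection of these. As in the work of Roudneff \cite{Roudneff2001a,Roudneff2001b}, we try to improve the family with the help of the unused vectors.

If $\dim W\le k$, then there are enough unused vectors to form the set $Y$ of Theorem \ref{thm:cones}. When that theorem applies, we add $Y_j$ to the $j$-th set, move the common point in the direction $z$, and $W$ grows.

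When it does not apply, $N$ is large and $Y$ has many positive circuits modulo one of the subspaces, say $F_1$. Each of them can be exchanged against a subset of the first set without moving the common point. If no such exchange enlarges the first set, then all these subsets are large. General position forces them to have small pairwise intersections, and a counting argument gives $N\le g_c(\delta)$, a contradiction.

\subsection{A constrained colorful Carath\'eodory theorem}

Call a subset of $Y\times[q]$ a \emph{partial transversal} if it contains at most one element of each color class $\{y\}\times[q]$. The next theorem follows the principle of \cite[Sec.\,3]{BKZ2026}: a sufficiently connected complex cannot be contained in a zero-avoiding complex. Our hypotheses are not literally the ones used there, so we give a direct proof.

\begin{theorem}\label{thm:caratheodory}
Let $E$ be a real vector space, let $Y$ be a finite set with $|Y|>\dim E$, and let $A\colon Y\times[q]\to E$ satisfy $\sum_{j}A(y,j)=0$ for every $y\in Y$. Let $\KK$ be a simplicial complex of partial transversals such that
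\begin{enumerate}[label=\normalfont{(\alph*)}]
\item every partial transversal in $\CC_A$ belongs to $\KK$, and
\item $\KK[I\times[q]]$ is homologically $(|I|-2)$-connected for all $\emptyset\ne I\subseteq Y$.
\end{enumerate}
Then $0\in\conv(A(\sigma))$ for some $\sigma\in\KK$.
\end{theorem}

\begin{proof}
For $I\subseteq Y$ put $E_I:=\spn A(I\times[q])$. Choose an inclusion-minimal $I$ with $\dim E_I<|I|$. Then $\dim E_J\ge|J|$ for all $J\subsetneq I$, and so $\dim E_I=|I|-1$. If $|I|=1$, then $\KK[I\times[q]]$ has a vertex by (b), and $A$ maps it to $0$. So let $|I|\ge2$.

Fix an inner product on $E_I$, with unit sphere $S\cong S^{|I|-2}$. The hyperplanes orthogonal to the non-zero vectors in $A(I\times[q])$ decompose $S$ into a regular cell complex. For an open cell $\tau$, let $\KK_\tau$ consist of the partial transversals $\sigma\subseteq I\times[q]$ such that $\langle\varphi,A(y,j)\rangle>0$ for all $(y,j)\in\sigma$ and $\varphi\in\tau$. By (a) we have $\KK_\tau\subseteq\KK$. If $\tau'$ lies in the closure of $\tau$, then $\KK_{\tau'}\subseteq\KK_\tau$.

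Let $J\subsetneq I$ be the set of those $y$ for which all vectors $A(y,j)$ are orthogonal to $\tau$. Since the vectors of each color sum to zero, $\KK_\tau$ is a join of $|I|-|J|$ nonempty discrete sets. Hence it is $(|I|-|J|-2)$-connected, whereas
\[
\dim\tau\le|I|-2-\dim E_J\le|I|-|J|-2 .
\]
By induction over the skeleta we obtain a continuous map $f\colon S\to\KK[I\times[q]]$ which sends the closure of each cell $\tau$ into $\KK_\tau$.

Suppose that $\KK\subseteq\CC_A$. Then the affine extension of $A$ maps $\KK[I\times[q]]$ into $E_I-\{0\}$. We have $\langle\varphi,A(f(\varphi))\rangle>0$ for all $\varphi\in S$, so $A\circ f$ is homotopic to the inclusion $S\to E_I-\{0\}$. Therefore $\KK[I\times[q]]$ has non-zero homology in degree $|I|-2$, contrary to (b).
\end{proof}

\section{Zero-avoiding complexes, and deleted joins thereof}\label{sec:avoiding}

We prove Theorem \ref{thm:connectivity} by removing one factor of the deleted join at a time. Section \ref{sec:avoiding:links} describes the effect of such a step, and Section \ref{sec:avoiding:filtration} constructs a decomposition of the factor for which the step is efficient.

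\subsection{Links and interval filtrations}\label{sec:avoiding:links}

The induction needs a class of complexes that is closed under taking links.

\begin{definition}
A complex on the ground set $Y$ \emph{has capacity $c\ge1$} if it contains $\CC_B$ for some $B\colon Y\to\R^c$ in linear general position. Every complex has capacity $0$.
\end{definition}

A complex of capacity $c$ contains all subsets of $Y$ with at most $c$ elements.

\begin{lemma}\label{lem:link}
If $\CC$ has capacity $c$, $\sigma\in\CC$, and $U\subseteq Y-\sigma$, then $\link_\CC(\sigma)[U]$ has capacity $\max\{c-|\sigma|,0\}$.
\end{lemma}

\begin{proof}
We may assume that $|\sigma|<c$. The induced function $B'\colon U\to\R^c/\spn B(\sigma)$ is in linear general position. Let $\tau\in\CC_{B'}$. In a non-negative linear dependence of $B$ on $\sigma\cup\tau$, the coefficients on $\tau$ vanish. So do those on $\sigma$, by linear independence. Hence $\sigma\cup\tau\in\CC_B\subseteq\CC$.
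\end{proof}

An \emph{interval filtration} of $\CC$ is an ordered partition of $\CC$ into intervals $[R,T]:=\{\sigma:R\subseteq\sigma\subseteq T\}$ such that the union of every initial segment of intervals is a subcomplex. The deleted join of zero complexes is understood to be $\{\emptyset\}$.

\begin{lemma}\label{lem:step}
Let $\CC_1,\ldots,\CC_q$ be complexes on $Y$, and fix an interval filtration of $\CC_q$. Suppose that for each of its intervals $[R,T]$, and each partition $T-R=\tau_1\sqcup\cdots\sqcup\tau_{q-1}$ with $\tau_j\in\CC_j$, the complex
\[
\KK_{T,\tau}:=\link_{\CC_1}(\tau_1)[Y-T]*_\Delta\cdots*_\Delta\link_{\CC_{q-1}}(\tau_{q-1})[Y-T]
\]
is homologically $(|Y-T|-2)$-connected. Then $\CC_1*_\Delta\cdots*_\Delta\CC_q$ is homologically $(|Y|-2)$-connected. In particular, this holds whenever $\CC_q$ is the full simplex on $Y$.
\end{lemma}

\begin{proof}
Grade augmented chain complexes by the cardinality of faces. We must show that there is no homology in grades below $|Y|$. It suffices to show this for the successive quotients of a filtration of the chain complex.

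First filter by the interval that contains $\sigma_q$. The quotient for $[R,T]$ is spanned by the faces $(\sigma_1,\ldots,\sigma_q)$ with $R\subseteq\sigma_q\subseteq T$. For such a face put $\tau_j:=\sigma_j\cap(T-R)$ for $j<q$, and filter further by $|\tau_1|+\cdots+|\tau_{q-1}|$. The resulting quotients are direct sums with one summand for each tuple $\tau$. Let $Z:=(T-R)-\bigcup_j\tau_j$. The summand of $\tau$ is the tensor product of the chain complex of the full simplex on $Z$ with that of $\KK_{T,\tau}$, defined by the formula above, and it is shifted up by $|T|-|Z|$.

If $Z\ne\emptyset$, then the summand is acyclic. If $Z=\emptyset$, then by assumption it has no homology in grades below $|T|+|Y-T|=|Y|$. For the last claim use the single interval $[\emptyset,Y]$.
\end{proof}

\subsection{A filtration from centerpoints}\label{sec:avoiding:filtration}

Suppose that $\CC_q$ has capacity $c$. By Lemma \ref{lem:link}, passing to $\KK_{T,\tau}$ lowers the difference between the total capacity and the size of the ground set by at most $c-|R|$. In return, the ground set loses $|T|$ elements. So we look for a filtration in which $T$ is large whenever $R$ is small. The tool is a linear version of Rado's centerpoint theorem \cite{Rado1946}.

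\begin{lemma}\label{lem:center}
Let $B\colon U\to\R^n$ be in linear general position, where $|U|\ge n\ge1$. There is a nonempty open set of vectors $z\in\R^n$ such that every linear functional $\varphi$ with $\varphi(z)>0$ satisfies $\varphi(B(y))>0$ for at least $\lceil|U|/(n+1)\rceil$ elements $y\in U$.
\end{lemma}

\begin{proof}
Put $b:=\lceil|U|/(n+1)\rceil-1$. Let $\Omega$ be the compact set of unit functionals that are positive on at most $b$ of the vectors $B(y)$. If $0\notin\conv(\Omega)$, then the vectors $z$ on which all members of $\Omega$ are negative form the required open set.

Otherwise take a minimal positive dependence among functionals $\varphi_0,\ldots,\varphi_j\in\Omega$. They span a space of dimension $j$, where $1\le j\le n$. At most $n-j$ of the vectors $B(y)$ lie in their common kernel, and on each of the others some $\varphi_l$ is positive. Hence $|U|\le(j+1)b+n-j$. If $b=0$, this contradicts $|U|\ge n$. If $b\ge1$, it contradicts $|U|>(n+1)b$.
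\end{proof}

For integers $N>c\ge1$, $0\le p\le c$, and $1\le i\le c$, put $n:=c+1-i$ and
\[
\rho_c(N,p,i):=\begin{cases}N-c,&\text{if }i\le p,\\[2pt] \big\lfloor\frac{n}{n+1}(N-p)\big\rfloor-n+1,&\text{if }i>p.\end{cases}
\]
The next proof groups sets of constraints by their optimal solution, as is customary in the combinatorial theory of linear programming; compare \cite{SharirWelzl1992}.

\begin{proposition}\label{prop:filtration}
Let $\CC$ be a complex of capacity $c\ge1$ on a ground set $Y$ of size $N>c$, and let $0\le p\le c$. Then $\CC$ has an interval filtration in which every interval $[R,T]$ satisfies one of the following:
\begin{enumerate}[label=\normalfont{(\arabic*)}]
\item $R=T$ and $|R|\ge c$;
\item $|R|=c-i$ for some $1\le i\le c$, and $|Y-T|\le\rho_c(N,p,i)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\CC_B\subseteq\CC$ with $B\colon Y\to\R^c$ in linear general position. Choose distinct $y_1,\ldots,y_p\in Y$, put $z_i:=B(y_i)$ for $i\le p$, and let $U:=Y-\{y_1,\ldots,y_p\}$. For $i=p+1,\ldots,c$ in turn, apply Lemma \ref{lem:center} to the function
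\[
U\to\R^c/\spn\{z_1,\ldots,z_{i-1}\}\cong\R^{c+1-i}
\]
induced by $B$, and lift the resulting vector to $z_i\in\R^c$. As we choose from an open set, we can keep the family formed by all $B(y)$ and by $z_{p+1},\ldots,z_i$ in linear general position. In the end $z_1,\ldots,z_c$ is a basis.

\smallskip
\emph{The functional of a set.} For $\sigma\subseteq Y$ and $i\in[c]$ define
\begin{align*}
H_i&:=\{\varphi\in(\R^c)^*:\varphi(z_1)=\cdots=\varphi(z_{i-1})=0,\ \varphi(z_i)=1\},\\
P_i(\sigma)&:=\{\varphi\in H_i:\varphi(B(y))\ge0\text{ for all }y\in\sigma\}.
\end{align*}
Call $\sigma$ \emph{feasible} if some $P_i(\sigma)$ is nonempty, and call the largest such $i$ its \emph{level}. Every non-zero functional has a multiple in some $H_i$. So all sets with fewer than $c$ elements are feasible.

Let $\sigma$ have level $i$. On $P_i(\sigma)$ we maximize $(\varphi(z_{i+1}),\ldots,\varphi(z_c))$ lexicographically. If the problem became unbounded at the coordinate $\varphi(z_l)$, then a recession direction would give an element of $P_l(\sigma)$, which is impossible as $l>i$. So the maximum is attained at a unique vertex $\varphi_\sigma$ of $P_i(\sigma)$.

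\smallskip
\emph{The intervals.} For $\varphi=\varphi_\sigma$ put
\[
T:=\{y\in Y:\varphi(B(y))\ge0\},\qquad R:=\{y\in Y:\varphi(B(y))=0\}-\{y_l:l\le\min\{p,i-1\}\}.
\]
Since $\varphi$ vanishes on $z_1,\ldots,z_{i-1}$, general position gives $|R|\le c-i$. At a vertex of a polyhedron in the $(c-i)$-dimensional space $H_i$, at least $c-i$ non-trivial constraints are tight. Hence $|R|=c-i$ and $R\subseteq\sigma\subseteq T$.

The polyhedra $P_i(R)$ and $P_i(\sigma)$ agree near $\varphi$, so by convexity $\varphi$ is also the lexicographic maximum of $P_i(R)$. Moreover $P_l(R)=\emptyset$ for $l>i$, because $\psi\in P_l(R)$ would give the larger element $\varphi+\psi\in P_i(R)$. It follows that the feasible sets $\sigma'$ with $\varphi_{\sigma'}=\varphi$ are exactly the members of $[R,T]$.

A non-negative linear dependence of $B$ on $T$ involves only vectors in the kernel of $\varphi$, and these are linearly independent. So $T\in\CC_B\subseteq\CC$.

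Order the intervals by decreasing level, and within one level by lexicographically decreasing $\varphi$. A subset of a feasible set $\sigma$ is feasible and does not occur later than $\sigma$. Finally, append the remaining faces of $\CC$ one at a time, in order of increasing size. They have at least $c$ elements, so they are of type (1). This is an interval filtration of $\CC$.

\smallskip
\emph{The size of $T$.} If $i\le p$, then $T$ contains the disjoint sets $R$ and $\{y_1,\ldots,y_i\}$, and so $|T|\ge c$. Let $i>p$ and $n=c+1-i$. Then $T$ contains $y_1,\ldots,y_p$ and the $n-1$ elements of $R$. By the choice of $z_i$ it also contains at least $\lceil(N-p)/(n+1)\rceil$ elements on which $\varphi\circ B$ is positive. In both cases $|Y-T|\le\rho_c(N,p,i)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:connectivity}}

The functions $g_c$ are chosen to fit Proposition \ref{prop:filtration} in the following sense. The proof is in Appendix \ref{sec:app}.

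\begin{lemma}\label{lem:g}
For every $c\ge1$ the following hold.
\begin{enumerate}[label=\normalfont{(\arabic*)}]
\item $g_c(\delta)=\delta$ for $\delta\le c$, and $g_c(\delta+1)\ge g_c(\delta)+1$ for all $\delta\ge1$.
\item For every $\delta>c$ there is a $p\in\{0,\ldots,c\}$ such that $\rho_c(N,p,i)\le g_c(\delta-i)$ for all $i\in[c]$ and all integers $N$ with $c<N\le g_c(\delta)$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:connectivity}]
Fix $c$. We prove the statement for arbitrary complexes $\CC_j$ of capacities $0\le c_j\le c$, by induction on $q$. If $q=0$, then $N=0$ and there is nothing to show. If $N\le c_q$, then $\CC_q$ is the full simplex and Lemma \ref{lem:step} applies. So let $N>c_q$.

We claim that $\CC_q$ has an interval filtration in which every interval satisfies either $R=T$ and $|R|\ge c_q$, or
\begin{equation}\label{eq:good-interval}
|R|=c_q-i,\qquad 1\le i<\delta,\qquad |Y-T|\le g_c(\delta-i).
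\end{equation}
If $c_q=0$, list the faces one at a time by increasing size. Otherwise we use Proposition \ref{prop:filtration}, as follows.

If $\delta\le c$, take the parameter $c_q$. Then $|Y-T|\le N-c_q$, and $1\le N-c_q\le\delta-i=g_c(\delta-i)$.

If $\delta>c$, put $\gamma:=c-c_q$, so that $c<N+\gamma\le g_c(\delta+\gamma)$. Let $p$ be given by Lemma \ref{lem:g}(2) for $\delta+\gamma$, and take the parameter $p':=\max\{p-\gamma,0\}$. For $1\le i\le c_q$ we have $i\le p'$ exactly when $i+\gamma\le p$, and also $N-p'\le N+\gamma-p$. Hence
\[
\rho_{c_q}(N,p',i)\le\rho_c(N+\gamma,p,i+\gamma)\le g_c(\delta-i).
\]
This proves the claim.

Now consider a complex $\KK_{T,\tau}$ as in Lemma \ref{lem:step}. By Lemma \ref{lem:link}, its $q-1$ factors have capacities at most $c$ whose sum is at least
\[
(N+\delta-1)-c_q-|T-R|=|Y-T|+\big(\delta-c_q+|R|\big)-1 .
\]
If $|R|\ge c_q$, the induction hypothesis applies with the parameter $\delta$. In case \eqref{eq:good-interval} it applies with the parameter $\delta-i$. Lemma \ref{lem:step} finishes the proof.
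\end{proof}

\section{Families of positive circuits}\label{sec:circuits}

This section is purely combinatorial. A nonempty family $\FF$ of $h$-element subsets of $Y$ is an \emph{exchange family} if for all $C\in\FF$ and $y\in Y-C$ there is exactly one $a\in C$ with $(C-\{a\})\cup\{y\}\in\FF$.

\begin{observation}\label{obs:exchange}
Let $B\colon Y\to\R^c$ be in linear general position, with $c\ge1$ and $0\in\conv(B(Y))$. The minimal non-faces of $\CC_B$, called \emph{positive circuits}, all have $c+1$ elements, and they form an exchange family. Indeed, for a positive circuit $C$ the cones spanned by the sets $B(C-\{a\})$ form a complete simplicial fan. By general position, $-B(y)$ lies in exactly one of these cones.
\end{observation}

\begin{proposition}\label{prop:count}
Let $\FF$ be an exchange family of $h$-element subsets of an $N$-element set, where $h\ge2$. Suppose that to each $C\in\FF$ is assigned an $h$-element subset $S(C)$ of a fixed $v$-element set, such that
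\begin{equation}\label{eq:labels}
|S(C)\cap S(C')|\le|C-C'|\qquad\text{for all distinct }C,C'\in\FF .
\end{equation}
Then $N\le g_{h-1}(v+h-2)$.
\end{proposition}

The proposition rests on three bounds. For $1\le j\le h-1$ put $M_j:=\binom{v}{j+1}\big/\binom{h}{j+1}$.

\begin{lemma}\label{lem:three-bounds}
In the situation of Proposition \ref{prop:count}, let $m:=N-h$. Then:
\begin{enumerate}[label=\normalfont{(\arabic*)}]
\item $N\le v(v-1)/(h-1)$.
\item If $v<h^2$, then $m\le h^2(v-h)/(h^2-v)$.
\item For every integer $L$ with $3\le L\le h-1$,
\[
m\le L-2+M_1+\sqrt{(L-1)(L-2)M_2}+(v-1)\Big(\frac{v}{h-L}\Big)^{1/L}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Call $|C-C'|$ the \emph{distance} of $C$ and $C'$, and join the members of $\FF$ at distance one by an edge. The neighbors of $C$ correspond to the inserted elements $y\in Y-C$, so this graph is $m$-regular. If two members contain a common set of size $h-j$, then by \eqref{eq:labels} their labels share no $(j+1)$-element subset. Hence, for $1\le j\le h-1$,
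\begin{equation}\label{eq:star}
\text{a set of size $h-j$ lies in at most $M_j$ members of $\FF$.}
\end{equation}

(1) Let $b$ be the largest number of members that contain a common set of size $h-1$. Sorting the neighbors of $C$ by the removed element gives $m\le h(b-1)$. So $N\le hb\le hM_1$.

(2) We use the standard argument for Johnson's bound \cite{Johnson1962}. The labels of these $b$ members pairwise share at most one element. The Cauchy--Schwarz inequality for the numbers of labels through each of the $v$ elements gives $(bh)^2/v\le bh+b(b-1)$. Thus $b\le v(h-1)/(h^2-v)$, and $m\le h(b-1)$ yields the claim.

(3) Let $\GG\subseteq\FF$ be a nonempty subfamily whose members contain a common set of size $h-j$, where $0\le j<h$. We first show that the average degree $\kappa$ of the graph induced on $\GG$ satisfies
\begin{equation}\label{eq:average}
\kappa\le M_1-1+\sqrt{j(j-1)M_2}.
\end{equation}
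Count the triples $(C,C_1,C_2)$ in $\GG$ in which $C_1$ and $C_2$ are neighbors of $C$ obtained by removing different elements of $C$. By \eqref{eq:star}, a member $C$ of degree $f$ in $\GG$ gives at least $f(f-M_1+1)$ triples. By convexity there are at least $|\GG|\,\kappa(\kappa-M_1+1)$ triples in total. In each triple the two inserted elements differ as well, so $C_1$ and $C_2$ have distance two. Given $C_1$, there are at most $\binom j2M_2$ choices for $C_2$, again by \eqref{eq:star}. Then $C$ arises from $C_1$ by inserting one of the two elements of $C_2-C_1$, and it is determined by that element. So $\kappa(\kappa-M_1+1)\le j(j-1)M_2$, which implies \eqref{eq:average}.

Fix $C_0\in\FF$, and let $\FF_j$ be the set of members at distance $j$ from $C_0$. Put
\[
\mu:=m-(L-1)-(M_1-1)-\sqrt{(L-1)(L-2)M_2}.
\]
We may assume that $\mu>0$. Let $j\le L-1$, and split $\FF_j$ into classes according to the intersection with $C_0$. Into a member $C\in\FF_j$ we can insert any of the $m-j$ elements outside $C\cup C_0$. The resulting neighbor lies either in the class of $C$ or in $\FF_{j+1}$. By \eqref{eq:average}, applied to each class, there are at least $\mu|\FF_j|$ edges between $\FF_j$ and $\FF_{j+1}$. A member of $\FF_{j+1}$ has at most $j+1$ neighbors in $\FF_j$, since the inserted element must belong to $C_0$. Hence $(j+1)|\FF_{j+1}|\ge\mu|\FF_j|$. Together with \eqref{eq:star} this gives
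\[
\mu^L\le L!\,|\FF_L|\le L!\binom hLM_L=\frac{v(v-1)\cdots(v-L)}{h-L}\le\frac{v(v-1)^L}{h-L}. \qedhere
\]
\end{proof}

Deducing Proposition \ref{prop:count} from Lemma \ref{lem:three-bounds} is a computation. It is carried out in Appendix \ref{sec:app:small} for $h\le5$ and in Appendix \ref{sec:app:compare} for $h\ge6$.

\section{Proofs of the Tverberg type theorems}\label{sec:proofs}

We begin with the theorem on cones. The map $A$ below is a version of Sarkaria's linearization \cite{Sarkaria1992} relative to a family of subspaces.

\begin{proof}[Proof of Theorem \ref{thm:cones}]
Let $E$ be the cokernel of the diagonal map $\R^D\to\bigoplus_{j=1}^q\R^D/F_j$. The kernel of this map is $W$, so $\dim E=c_1+\cdots+c_q-\delta=N-1$. Let $A(y,j)\in E$ be the class of the vector that has $B_j(y)$ in the $j$-th summand and $0$ elsewhere. Then $\sum_jA(y,j)=0$ for every $y\in Y$.

We apply Theorem \ref{thm:caratheodory} to $\KK:=\CC_{B_1}*_\Delta\cdots*_\Delta\CC_{B_q}$. Condition (a) holds because $A(-,j)$ is the composition of $B_j$ with a linear map. For (b), note that $\KK[I\times[q]]$ is the deleted join of the zero-avoiding complexes of the restrictions $B_j|_I$. Under assumption (1) it is homologically $(|I|-2)$-connected by Theorem \ref{thm:connectivity}. Under assumption (2) one of its factors is a full simplex, and Lemma \ref{lem:step} gives the same.

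We obtain a face $(Y_1,\ldots,Y_q)\in\KK$ and coefficients $\lambda_y\ge0$, not all zero, with $\sum_j\sum_{y\in Y_j}\lambda_yA(y,j)=0$. By the definition of $E$, there is a vector $z\in\R^D$ with
\[
z\equiv\sum_{y\in Y_j}\lambda_y\,y\pmod{F_j}\qquad\text{for all }j\in[q].
\]
Choose $j$ such that $\lambda_y>0$ for some $y\in Y_j$. Since $Y_j\in\CC_{B_j}$, we have $z\notin F_j$, and so $z\notin W$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:reay}]
Put $D:=d+1$, and identify $\R^d$ with the affine hyperplane in $\R^D$ on which the last coordinate is $1$. By general position, a subset of $X$ is linearly independent exactly when it has at most $D$ elements.

Call $(X_1,\ldots,X_r)$ an \emph{admissible family} if the $X_j$ are pairwise disjoint, nonempty, linearly independent subsets of $X$ and the set
\[
\Gamma:=\bigcap_{j=1}^r\Big\{\sum_{a\in X_j}\lambda_a\,a:\lambda_a>0\text{ for all }a\in X_j\Big\}
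\]
is nonempty. Admissible families exist by the theorems of Tverberg and Carath\'eodory. Put $F_j:=\spn X_j$ and $W:=F_1\cap\cdots\cap F_r$. Then $\Gamma$ is an open cone in $W$, and so $\bigcap_j\conv(X_j)$ has dimension $\dim W-1$.

Choose an admissible family for which $\dim W$ is maximal and, subject to this, $|X_1|+\cdots+|X_r|$ is maximal. If $\dim W\ge k+1$, we add the unused points to $X_1$ and are done. So suppose that $\dim W\le k$.

Put $\delta:=D-\dim W\ge1$ and $c_j:=D-|X_j|$. Number the sets so that $c:=c_1$ is the largest of the $c_j$, and so that $c_j\ge1$ exactly for $j\le q$. The number of unused points is
\[
(r-1)D+k+1-\sum_{j=1}^r(D-c_j)=\sum_{j=1}^qc_j-D+k+1\ge\sum_{j=1}^qc_j-\delta+1=:N .
\]
Let $Y$ be a set of $N$ unused points. Any $c_j$ of them are linearly independent together with $X_j$. So the projections $B_j\colon Y\to\R^D/F_j$ are in linear general position.

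\smallskip
\emph{Step 1: $N>g_c(\delta)$ and $0\in\conv(B_1(Y))$.} Otherwise Theorem \ref{thm:cones} gives $z\notin W$ and disjoint sets $Y_j\subseteq Y$ with $z\in F_j+\cone(Y_j)$ for $j\le q$. Put $Y_j:=\emptyset$ for $j>q$. Take each $Y_j$ inclusion-minimal. Then $Y_j$ is linearly independent modulo $F_j$, and all its coefficients in the representation of $z$ are positive. For $x\in\Gamma$ and small $\varepsilon>0$, the vector $x+\varepsilon z$ shows that $(X_j\cup Y_j)_{j\in[r]}$ is admissible. The spans of these sets all contain $W$ and $z$. This contradicts the maximality of $\dim W$.

\smallskip
\emph{Step 2: exchanges.} Put $h:=c+1$. By Step 1 and Observation \ref{obs:exchange}, the positive circuits of $B_1$ form an exchange family $\FF$ of $h$-element subsets of $Y$. For each $C\in\FF$ fix a relation
\[
\sum_{y\in C}\lambda^C_y\,y=\sum_{a\in X_1}\mu^C_a\,a\qquad\text{with all }\lambda^C_y>0 .
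\]
The last coordinate shows that some $\mu_a^C$ is positive. Let $(\alpha_a)_{a\in X_1}$ be the coordinate functionals on $F_1$ for the basis $X_1$. They are positive on $\Gamma$. Choose $x\in\Gamma$ such that any two of the finitely many functionals $\alpha_a/\mu_a^C$ with $\mu_a^C>0$ agree at $x$ only if they agree on all of $W$.

Let $t_C>0$ be the minimum of $\alpha_a(x)/\mu_a^C$ over all $a$ with $\mu_a^C>0$, and let $S(C)\subseteq X_1$ be the set where it is attained. Then
\begin{equation}\label{eq:exchange}
x=\sum_{a\in X_1}\big(\alpha_a(x)-t_C\mu_a^C\big)a+t_C\sum_{y\in C}\lambda_y^C\,y
\end{equation}
represents $x$ with strictly positive coefficients on $X_1^C:=(X_1-S(C))\cup C$. This set has $D+1-|S(C)|\le D$ elements, so $(X_1^C,X_2,\ldots,X_r)$ is admissible.

By the choice of $x$, the set $S(C)$ stays the same when $x$ moves slightly within $W$. Hence $W\subseteq\spn X_1^C$, and the new family also has maximal $\dim W$. The second maximality condition gives $|X_1^C|\le|X_1|=D-c$, that is,
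\begin{equation}\label{eq:large}
|S(C)|\ge h .
\end{equation}

For distinct $C,C'\in\FF$, equation \eqref{eq:exchange} gives two different representations of $x$. So $X_1^C\cup X_1^{C'}$ is linearly dependent, and general position yields
\[
D+1\le|X_1^C\cup X_1^{C'}|=\big(D-c-|S(C)\cap S(C')|\big)+\big(h+|C-C'|\big).
\]
This is exactly the inequality \eqref{eq:labels}.

\smallskip
\emph{Step 3: counting.} Call $a,a'\in X_1$ equivalent if $\alpha_a|_W$ and $\alpha_{a'}|_W$ are proportional. These restrictions are non-zero and span $W^*$, so there are at least $\dim W$ classes. By the choice of $x$, each $S(C)$ lies in one class. Pick one element from each class, and identify all the picked elements with each other. The resulting quotient of $X_1$ has at most
\[
|X_1|-\dim W+1=\delta-c+1=:v
\]
elements. The quotient map is injective on each class, and the images of two different classes share just one element. So \eqref{eq:large} and \eqref{eq:labels} remain true for the images of the sets $S(C)$. Shrink each image to exactly $h$ elements, and enlarge the quotient to exactly $v$ elements. Now Proposition \ref{prop:count} gives $N\le g_c(v+h-2)=g_c(\delta)$, which contradicts Step 1.
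\end{proof}

\appendix

\section{Estimates for the functions \texorpdfstring{$g_c$}{g}}\label{sec:app}

Here we prove Lemma \ref{lem:g} and Proposition \ref{prop:count}. We fix $c$ and write $g:=g_c$ and $h:=c+1$.

\subsection{The cases \texorpdfstring{$c\le4$}{c at most 4}}\label{sec:app:small}

Put $\Phi(\delta):=(\delta-c+1)(\delta-c)/c$. Define $g(\delta):=\delta$ for $\delta\le c$. The next values are given by Table \ref{tbl:g}. Beyond the table, that is, for $\delta\ge4,8,13,19$ when $c=1,2,3,4$ respectively, put $g(\delta):=\lceil\Phi(\delta)\rceil$.

\begin{table}[ht]
\centering\small
\setlength{\tabcolsep}{3.5pt}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{c|*{17}{c}}
$\delta$&2&3&4&5&6&7&8&9&10&11&12&13&14&15&16&17&18\\\hline
$c=1$&$3_0$&$7_0$\\
$c=2$&&$4_1$&$6_1$&$9_0$&$13_0$&$19_0$\\
$c=3$&&&$5_2$&$6_2$&$8_2$&$11_1$&$14_1$&$17_1$&$23_0$&$28_0$&$35_0$\\
$c=4$&&&&$6_3$&$7_3$&$9_2$&$11_2$&$14_1$&$16_1$&$20_1$&$24_1$&$27_1$&$32_0$&$38_0$&$43_0$&$50_0$&$59_0$
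\end{tabular}
\medskip
\caption{Values of $g_c(\delta)$. The subscript is the parameter $p$ of Lemma \ref{lem:g}(2).}
\label{tbl:g}
\end{table}

By inspection, Lemma \ref{lem:g}(1) holds, and $g(\delta)\ge\Phi(\delta)$ for all $\delta\ge c$. Since $\Phi(v+h-2)=v(v-1)/(h-1)$, Proposition \ref{prop:count} follows from Lemma \ref{lem:three-bounds}(1).

For Lemma \ref{lem:g}(2), put $G:=g(\delta-i)$ and $n:=c+1-i$. As $g$ takes integer values, the required inequalities are equivalent to
\[
g(\delta)\le G+c\quad\text{for }i\le p,\qquad\qquad g(\delta)\le p+n+G+\lceil G/n\rceil\quad\text{for }i>p .
\]
Each entry of the table is the minimum of these $c$ upper bounds for the indicated $p$. Beyond the table take $p=0$. The upper bounds are integers and $G\ge\Phi(\delta-i)$, so it suffices that $\Phi(\delta)\le n+(1+1/n)\Phi(\delta-i)$. With $u:=\delta-i-c+1$ this reads
\[
ni(2u+i-1)\le cn^2+u(u-1).
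\]
At the first value of $\delta$ beyond the table, and for $i=1,\ldots,c$, these inequalities are
\[
\begin{array}{ll}
c=1:\quad 6\le7; & c=3:\quad 60\le117,\ \ 76\le84,\ \ 54\le59;\\[2pt]
c=2:\quad 24\le38,\ \ 22\le22;\qquad & c=4:\quad 120\le274,\ \ 174\le218,\ \ 168\le172,\ \ 108\le136 .
\end{array}
\]
When $\delta$ grows by one, the left side grows by $2ni$ and the right side by $2u$, and $u\ge ni$ throughout. So they hold for all larger $\delta$.

\subsection{Proof of Lemma \ref{lem:g} for \texorpdfstring{$c\ge5$}{c at least 5}}\label{sec:app:recursion}

We use two elementary facts for $t\ge0$. First, $1-e^{-t}\le2t/(2+t)$. Second, the function $\psi(t):=t/(e^t-1)$, with $\psi(0):=1$, is decreasing and convex, and $\psi(t)\ge1-t/2$.

Part (1) is clear from \eqref{eq:g}. For part (2) let $\delta\ge h$, and put
\[
a:=\delta-h,\qquad m:=g(\delta)-h=\beta(e^{a/\beta}-1),\qquad\Delta(i):=g(\delta)-g(\delta-i).
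\]
Let $p$ be the largest element of $\{0,\ldots,c\}$ with $\Delta(p)\le c$. For $i\le p$ we get $N-c\le g(\delta-i)$, as required. Now let $P:=p+1\le i\le c$, so that $\Delta(P)>c$, and put $n:=h-i$. It suffices to prove $\frac n{n+1}(g(\delta)-p)-n+1\le g(\delta-i)$, which is the same as
\begin{equation}\label{eq:goal}
(n+1)\Delta(i)\le np+n^2-1+m+h .
\end{equation}
With the integer $s:=i-n$ we have $h=2n+s$ and
\begin{equation}\label{eq:identity}
4\beta-2i(2n+1)=s(s-1)\ge0 .
\end{equation}

\smallskip
\emph{Case 1: $a<i$.} Put $\varepsilon:=m-a$. Then $\Delta(i)=i+\varepsilon$, and \eqref{eq:goal} becomes
\[
(n+1)\varepsilon+n(i-P)\le m+n^2-1 .
\]
From $i\le c<\Delta(P)\le P+\varepsilon$ we get $i-P<\varepsilon$. So it suffices that $(2n+1)\varepsilon\le m$. This follows from $\varepsilon=m(1-\psi(a/\beta))\le mi/(2\beta)$ and \eqref{eq:identity}.

\smallskip
\emph{Case 2: $a\ge i$.} Put $w:=m+\beta$. For $l\le i$ we have $\Delta(l)=w(1-e^{-l/\beta})\le2wl/(2\beta+l)$. In view of \eqref{eq:identity}, inequality \eqref{eq:goal} follows from
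\begin{equation}\label{eq:goal2}
\frac{w\,s(s-1)}{4\beta+2i}\ \ge\ \beta-h-n^2+1-np\ =\ n\Big(s-P-\frac12\Big)+\frac{s^2-3s}{4}+1 .
\end{equation}
We will use that $\beta/(4\beta+2i)\ge\frac14(1-2/h)$.

Suppose that $s\le1$. The right side of \eqref{eq:goal2} is largest for $P=1$. It is then convex in $s$, with the values $(2-n-3n^2)/4$ at $s=1-n$ and $(1-n)/2$ at $s=1$. Since $s\ge1-n$, it is at most $0$, while the left side is at least $0$.

Suppose that $2\le s\le P$. The right side is at most $(s-1)(s-2)/4$. The left side is at least this number, because $w\ge\beta$ and $1-2/h\ge1-2/s$.

Finally suppose that $P\le s-1$. From $c<\Delta(P)\le wP/\beta$ and $c(1-2/h)>h-3$ we see that the left side is larger than
\[
(2n+s-3)\,\frac{s(s-1)}{4P}.
\]
If $s=2$, then $P=1$, and $n\ge2$ because $h\ge6$. So this number is $n-\frac12\ge\frac{n+1}2$, as needed. If $s\ge3$, then $(s-3)s(s-1)/(4P)\ge(s^2-3s)/4$, and it remains to check that
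\[
\frac{s(s-1)}{2P}+P\ge s+\frac12 .
\]
For $s=3$ this holds for both $P=1$ and $P=2$. For $s\ge4$ the left side is at least $\sqrt{2s(s-1)}\ge s+\frac12$. \qed

\subsection{Proof of Proposition \ref{prop:count} for \texorpdfstring{$h\ge6$}{h at least 6}}\label{sec:app:compare}

Let $m:=N-h$ as in Lemma \ref{lem:three-bounds}, and put
\[
t:=\frac{v-2}{\beta},\qquad\xi:=\frac{v-h}{h(h-1)}\ge0 .
\]
We have to show that $m\le\beta(e^t-1)=(v-2)/\psi(t)$. For fixed $h$, the number $t$ is a positive increasing affine function of $\xi$. Its value at $\xi=3/4$ is $3-\frac{2h+8}{h(h+1)}\ge2.52$.

\smallskip
\emph{Case 1: $\xi\le3/4$.} Lemma \ref{lem:three-bounds}(2) says that $m\le h^2\xi/(1-\xi)$. So it suffices to prove
\[
h^2\xi\,\psi(t)\le(v-2)(1-\xi).
\]
As $\psi\le1$ and $\psi(2.52)<0.2275$, convexity gives $\psi(t)\le1-1.03\,\xi$. Moreover $h^2\xi=(v-2)+2-(1-\xi)h$. If $\xi\le2/3$, then $h^2\xi\le v-2$ and we are done. If $2/3<\xi\le3/4$, then $v-2\ge24$ and $h^2\xi\le v-2+\frac12\le\frac{49}{48}(v-2)$. In this range $\frac{49}{48}(1-1.03\,\xi)\le1-\xi$, and we are done again.

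\smallskip
\emph{Case 2: $\xi>3/4$.} Now $t\ge2.52$. Let $L$ be the largest integer with $(L-1)(L-2)\le h-3$. Then $3\le L\le h/2$ and $h\le L^2-L+2$. We claim that
\[
\frac{h^2}{h-L}\le2.35^L\qquad\text{and}\qquad L-2\le\frac{\beta}{10}.
\]
For $L=3$ we have $h\le8$ and $h^2/(h-3)\le12.8<2.35^3$. For $L\ge4$ we have $h^2/(h-L)\le2h\le2(L^2-L+2)\le2.35^L$. The second claim follows from $L-2\le(h-3)/3\le h(h+1)/40$.

Put $x:=v/h^2$. Then $M_1\le1.2\,x(v-1)$. Since $h(h-3)\le(h-1)(h-2)$, we also have $(L-1)(L-2)M_2\le x(v-1)^2$. So Lemma \ref{lem:three-bounds}(3) gives
\[
m\le\frac\beta{10}+(v-1)\big(1.2\,x+\sqrt x+2.35\,x^{1/L}\big).
\]
Here $(v-1)/\beta\le t+0.1$ and $x\le\frac7{24}t+\frac1{18}\le\bar x$, where $\bar x:=0.315\,t\ge0.79$. We estimate $\sqrt x\le(1+\bar x)/2$ and $x^{1/L}\le\max\{1,\bar x^{1/3}\}\le0.74+\bar x/3$, and obtain
\[
\frac m\beta\le Q(t):=0.1+(t+0.1)(2.24+0.79\,t).
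\]
Now $Q(2.52)<11.2$, $Q'(2.52)<6.4$, and $Q''=1.58$, whereas $e^{2.52}>12.4$. Hence $Q(t)<e^t-1$ for all $t\ge2.52$. \qed

\end{document}
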